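\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[The maximal order of vanishing]{On the maximal order of vanishing for Schr\"odinger operators with $L^q$ potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the order of vanishing of solutions to $\Delta u=Vu$ by a power of $\|V\|_{L^q}$. We determine the optimal power for every $q>1$ in the plane, and for $\frac{n+1}{2}\le q\le\frac{n+2}{2}$ in every dimension $n\ge 3$. For the other finite $q>n/2$ we lower the known powers. The proof combines a resolvent estimate, obtained from spectral cluster bounds, with Carleman weights built from weighted Fekete points of the solution.
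\end{abstract}

\maketitle

\section{Introduction and statement of results}

This paper is concerned with the question of how fast a solution of a Schr\"odinger equation can vanish at a point, when only an $L^q$ norm of the potential is known. Let $B_r=B(0,r)\subset\R^n$, $n\ge2$, and let $q>n/2$. We consider complex-valued $u\in H^1_{\rm loc}(B_{10})$ and $V$ such that
\begin{equation}\label{eq_class}
\Delta u=Vu\ \text{ in }B_{10},\quad \|V\|_{L^q(B_{10})}\le M,\quad \sup_{B_{10}}|u|\le C_0,\quad \sup_{B_1}|u|\ge1,
\end{equation}
where $M\ge2$ and $C_0\ge 1$. Let $\gamma_*(n,q)$ be the infimum of the numbers $\gamma$ for which \eqref{eq_class} implies
\begin{equation}\label{eq_problem}
S(r):=\sup_{B_r}|u|\ge r^{CM^\gamma},\quad 0<r\le 1/2,
\end{equation}
with $C$ independent of $u$, $V$, $M$ and $r$. The problem is to find $\gamma_*(n,q)$.

For bounded potentials the answer is $2/3$. The upper bound is due to Bourgain and Kenig \cite{BK}. The lower bound comes from Meshkov's example \cite{Me} of a nonzero solution in $\R^2$, with $V$ bounded and complex-valued, which is $\mathcal O(e^{-c|x|^{4/3}})$.

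For finite $q$, strong unique continuation is the theorem of Jerison and Kenig \cite{JK}. Quantitative versions were given by Klein and Tsang \cite{KT}, Davey and Zhu \cite{DZ1,DZ2}, and Davey \cite{Da}; see also Caro, Ervedoza and Thabouti \cite{CET}. The best bounds known to us, from \cite{Da} for $n\ge3$ and \cite{DZ1} for $n=2$, are
\begin{equation}\label{eq_old}
\gamma_*\le\frac{4q}{6q-3n+2}\quad(q>n),\qquad \gamma_*\le\frac{4nq}{(3n+2)(2q-n)}\quad(q\le n).
\end{equation}
They tend to infinity as $q\to n/2$. As far as we know, $\gamma_*$ has not been determined for any finite $q$.

To state our results, we set $a=2q-n>0$ and $\gamma=q/\kappa$, where
\[
\kappa=\begin{cases}
1+a,& 1\le a\le2,\ \text{ or }\ n=2\text{ and }a<1,\\
(3a+6)/4,& a\ge2,\\
\max(1+a/2,\,2a),& n\ge3\text{ and }a<1.
\end{cases}
\]

\begin{thm}\label{thm_main}
Let $n\ge2$ and $n/2<q<\infty$. There is a constant $C=C(n,q,C_0)$ such that \eqref{eq_class} implies
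\[
\sup_{B_r}|u|\ge r^{CM^\gamma(\log 2M)^C},\quad 0<r\le1/2.
\]
\end{thm}

The exponent $\gamma$ is smaller than \eqref{eq_old} for all $n$ and all finite $q$. In the opposite direction we have the following examples, in which the potential lives in a thin tube around a circle.

\begin{thm}\label{thm_ex}
Let $n\ge2$. For each integer $N\ge4$ there are real-valued $V\in C_0^\infty(B_1)$ and $u\in C^\infty(B_{10})$ such that $\Delta u=Vu$, $\sup_{B_{10}}|u|=\sup_{B_1}|u|=1$, $u(x)=\mathcal O(|x|^N)$, and
\[
\|V\|_{L^q}\le C_nN^{2-(n-1)/q},\quad 1\le q\le\infty.
\]
\end{thm}

\begin{cor}\label{cor_main}
We have
\begin{align*}
\gamma_*(2,q)&=\max\Big(\frac23,\frac{q}{2q-1}\Big),&& 1<q<\infty,\\
\gamma_*(n,q)&=\frac{q}{2q-n+1},&& n\ge3,\quad \frac{n+1}2\le q\le\frac{n+2}2.
\end{align*}
Furthermore, $\gamma_*(n,q)\to n/2$ as $q\to n/2$, in every dimension.
\end{cor}

For example, if $V\in L^2$, the optimal exponent is $2/3$ in the plane and $1$ in $\R^3$, whereas \eqref{eq_old} gives $1$ and $24/11$. We do not determine $\gamma_*$ when $n\ge3$ and $q\notin[\frac{n+1}2,\frac{n+2}2]$. There we only show that $\max(\frac23,\frac q{2q-n+1})\le\gamma_*\le\gamma$. We have not tried to optimize the power of the logarithm.

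The analytic input of the proof is the method by which Krupchyk and Uhlmann \cite{KU}, following \cite{BSSY}, obtain uniform $L^p$ resolvent estimates on compact manifolds: the multiplier is cut into spectral windows, each window is controlled by cluster bounds, and the pieces are summed dyadically. The Laplacian conjugated by a linear weight is a family of operators $-\Delta-z^2$ on a torus with $|\operatorname{Im}z|\ge1/2$, so the method applies to it. The resulting Carleman estimate is essentially known, see \cite{KRS,DKS}.

The new point is the way in which this estimate is used. We let $N$ points repel each other almost logarithmically in the external field $\log|u|$. If $u$ vanishes too fast, the points stay away from the boundary. Each of them is then an interior maximum of $e^{\psi}|u|$, where $\psi$ is generated by the other points. Such a maximum forces $\int|V|^q$ to be large nearby, in terms of $|\nabla\psi|$. Finally, a virial inequality shows that $|\nabla\psi|$ is at least $N$ on average.

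Several ingredients have predecessors. Weights chosen according to the solution go back to Wolff \cite{Wo}, and weights with many logarithmic poles were used on surfaces by Donnelly and Fefferman \cite{DF}. For weighted Fekete points see \cite{ST}. Our convexity condition is the $2$-plurisubharmonicity of \cite{HL}. Critical points of the weight are avoided by a variant of Burq's device of using two weights \cite{Bu}. In the plane we also use a matrix of Calogero type \cite{Ca}, which gives a discrete relative of the inequality behind the theorem of Jones and Wolff \cite{JW}.

Theorem \ref{thm_main} is proved in Section \ref{sec_2}, and Theorem \ref{thm_ex} and Corollary \ref{cor_main} in Section \ref{sec_3}.

\section{Proof of Theorem \ref{thm_main}}\label{sec_2}

Constants $c,C>0$ depend only on $n$, $q$ and $C_0$, and may change from line to line. We set
\[
b=\min(a,1+a/2),\qquad \frac1p=\frac12+\frac1{2q},\qquad\frac1{p'}=\frac12-\frac1{2q}.
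\]
Solutions of $\Delta u=Vu$ with $V\in L^q$ are continuous and belong to $W^{2,q}_{\rm loc}$. The Caccioppoli inequality and the local $L^2$--$L^\infty$ bound hold on a ball of radius $\rho$, with the usual scaling and uniform constants, whenever $\rho^{a/q}\|V\|_{L^q}\le1$.

\subsection{A consequence of the spectral cluster estimates}

Let $Q=\sqrt{-\Delta}$ on $\mathbb T^{n-1}=(\R/2\pi\mathbb Z)^{n-1}$, and let $p_0=2n/(n-2)$. Sogge's theorem \cite{So} states that
\begin{equation}\label{eq_cluster}
\|1_{[l,l+1)}(Q)\|_{L^2\to L^{p_0}}\le C(1+l)^{\frac{n-2}{2n}},\quad l\ge0.
\end{equation}
For $n=2$ this is trivially true with $p_0=\infty$.

\begin{lem}\label{lem_carleman}
For $k\in\R^n$, $|k|\ge2$, and $v\in C_0^\infty(B_1)$, we have
\[
|k|^{b/q}\|e^{k\cdot x}v\|_{L^{p'}}\le C\log|k|\,\|e^{k\cdot x}\Delta v\|_{L^p}.
\]
\end{lem}

\begin{proof}
After a rotation, $k\cdot x=\lambda x_n$ with $\lambda=|k|$. We work on $\mathbb T^{n-1}\times[-\pi,\pi]$ and, as in \cite{Ha}, expand in the basis $e^{ijx_n}$, $j\in\mathbb Z+1/2$. Then $-e^{\lambda x_n}\Delta e^{-\lambda x_n}$ acts as $m(Q,j)$, where
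\[
m(t,j)=t^2-(\lambda-ij)^2,\qquad |m(t,j)|\ge c(|t-\lambda|+|j|)(t+\lambda+|j|).
\]
For dyadic $\mu\ge1/2$, let $\Pi_\mu$ be the projection onto $\mu\le|Q-\lambda|+|j|<2\mu$. It involves $\mathcal O(\mu)$ values of $j$ and $\mathcal O(\mu)$ unit windows for $Q$. We use Bernstein's inequality in $x_n$, Minkowski's inequality, and \eqref{eq_cluster} with the Cauchy--Schwarz inequality over the windows, to get
\[
\|\Pi_\mu\|_{L^2\to L^{p_0}}\le C\mu^{\frac1n+\frac12}(\lambda+\mu)^{\frac{n-2}{2n}}.
\]
Interpolating with the $L^2$ bound and factoring through $L^2$, as in \cite[Lemma 2.2]{KU}, we obtain
\[
\|m^{-1}\Pi_\mu\|_{L^p\to L^{p'}}\le \frac{C\|\Pi_\mu\|^2_{L^2\to L^{p'}}}{\mu(\lambda+\mu)}\le C\mu^{\frac{n+2}{2q}-1}(\lambda+\mu)^{\frac{n-2}{2q}-1}.
\]
The terms with $\mu\ge\lambda$ have sum $\mathcal O(\lambda^{-a/q})$. Each of the remaining $\mathcal O(\log\lambda)$ terms is at most $C\max(\lambda^{-a/q},\lambda^{\frac{n-2}{2q}-1})=C\lambda^{-b/q}$.
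\end{proof}

From now on $L$ denotes a sufficiently large number.

\begin{lem}\label{lem_linear}
Let $\Delta u=Vu$ in $B_1$, $u(0)=1$, and $2\le|k|\le e^{L^2}$. If $e^{k\cdot x}|u|\le e^{-L^3}$ for $1/2\le|x|<1$, then $\|V\|_{L^q(B_1)}\ge cL^{-2}|k|^{b/q}$.
\end{lem}

\begin{proof}
Assume the contrary, with $c$ small. Let $\chi\in C_0^\infty(B_{5/6})$ equal $1$ on $B_{2/3}$. Lemma \ref{lem_carleman} extends by density to $\chi u\in W^{2,p}$. By H\"older's inequality the term $\chi Vu$ can be absorbed, and thus
\[
\|e^{k\cdot x}\chi u\|_{L^{p'}}\le CL^2\|e^{k\cdot x}(2\nabla\chi\cdot\nabla u+u\Delta\chi)\|_{L^p}.
\]
Since $b\le a$, the interior estimates apply on balls of radius $(100|k|)^{-1}$, where the weight is essentially constant. They show that the left side is at least $c|k|^{-n/p'}$, and that the right side is at most $CL^2|k|e^{-L^3}$. This is impossible for large $L$.
\end{proof}

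\subsection{The potential near a weighted maximum}

For a symmetric matrix $H$, let $\tr_2H$ be the sum of its two smallest eigenvalues. This is the minimum of $He\cdot e+He'\cdot e'$ over orthonormal pairs $e,e'$, and therefore $\tr_2(H+H')\ge\tr_2H+\tr_2H'$.

\begin{prop}\label{prop_local}
Let $\Delta u=Vu$ in $B=B(y,\rho)$, and let $\psi\in C^3(B)$ be real-valued. Assume that for some $f\ge L^{70}\rho^{-2}$,
\[
\|\psi''(y)\|\le f,\quad \tr_2\psi''(y)\ge \frac fL,\quad \sup_B|\psi'''|\le \frac{Lf}\rho,\quad |\nabla\psi(y)|\le e^{L^2/2}f^{1/2}.
\]
If $e^\psi|u|$ attains a positive maximum over $B$ at $y$, then
\begin{equation}\label{eq_local}
\int_B|V|^q\,dx\ge L^{-C}\big(|\nabla\psi(y)|+f^{1/2}\big)^b f^{(a-b)/2}.
\end{equation}
\end{prop}

\begin{proof}
Let $\delta=(L^5/f)^{1/2}$. Replace $u$ by $u(y+\delta x)/u(y)$ and $V$ by $\delta^2V(y+\delta x)$, and put $k=\delta\nabla\psi(y)$, $H=\delta^2\psi''(y)$. For $|x|\le L^8$ the point $y+\delta x$ lies in $B$, and the cubic Taylor remainder of $\psi$ is at most $CL^{65/2}(f\rho^2)^{-1/2}\le1$. Hence
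\begin{equation}\label{eq_quad}
\log|u(x)|+k\cdot x+\tfrac12Hx\cdot x\le1,\qquad u(0)=1,
\end{equation}
for $|x|\le L^8$, where $\|H\|\le L^5$ and $\tr_2H\ge L^4$. The rescaling multiplies $\int|V|^q$ by $\delta^a$. It is therefore enough to prove that
\begin{equation}\label{eq_goal}
\|V\|_{L^q(B_{L^8})}\ge cL^{-2}(1+|k|)^{b/q}.
\end{equation}

\emph{Large gradient.} Let $L^{11}\le|k|\le e^{L^2}$. Here we shall only use \eqref{eq_quad} on $B_2$, together with $\|H\|\le2L^5$ and $\tr_2H\ge\theta:=L^4/2$. Write $k=|k|e$, and set
\[
w=\frac1{|k|}\Big(\frac\theta4e-\frac12He\Big),\quad \sigma(x)=1-2w\cdot x+|w|^2|x|^2,\quad \Phi(x)=\frac{x-|x|^2w}{\sigma(x)}.
\]
The map $\Phi$ is the composition of an inversion, a translation and an inversion. Thus $v=\sigma^{1-n/2}u\circ\Phi$ solves $\Delta v=\sigma^{-2}(V\circ\Phi)v$ in $B_1$, and $v(0)=1$. We have $|w|\le CL^5/|k|$, and on $B_1$,
\[
\Phi(x)=x+2(w\cdot x)x-|x|^2w+\mathcal O(|w|^2).
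\]
Writing $x=te+x'$ with $x'\perp e$, we find that
\begin{align*}
k\cdot\Phi+\tfrac12H\Phi\cdot\Phi&=k\cdot x+\tfrac\theta4(t^2-|x'|^2)+\tfrac12\big(Hx'\cdot x'+(He\cdot e)|x'|^2\big)+\mathcal O(L^{10}/|k|)\\
&\ge k\cdot x+\tfrac\theta4|x|^2-1.
\end{align*}
By \eqref{eq_quad}, $e^{k\cdot x}|v|\le Ce^{-\theta|x|^2/4}$ on $B_1$. Lemma \ref{lem_linear} applied to $v$ gives $\|V\|_{L^q(B_2)}\ge cL^{-2}|k|^{b/q}$.

\emph{Small gradient.} Let $|k|<L^{11}$. Put $H_1=H-\frac14L^4I$, so that $\|H_1\|\le 2L^5$ and $\tr_2H_1\ge\theta$. Let $e$ be a unit eigenvector of $H_1$ with a positive eigenvalue, and consider
\[
G(x)=\log|u(x)|+k\cdot x+\tfrac12H_1x\cdot x+2L^{11}|x\cdot e|.
\]
We have $G(0)=0$, and $G\le1-\frac18L^4|x|^2+2L^{11}|x|$ by \eqref{eq_quad}. Hence $G$ attains its maximum over $B_{L^8}$ at a point $x_*$ with $|x_*|\le17L^7$. Choose $\epsilon=\pm1$ with $\epsilon x_*\cdot e\ge0$. Then $x_*$ remains a maximum point when $|x\cdot e|$ is replaced by $\epsilon x\cdot e$. The gradient at $x_*$ of the resulting quadratic weight is
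\[
k_1=k+H_1x_*+2\epsilon L^{11}e.
\]
It satisfies $|k_1|\le L^{13}$ and $\epsilon k_1\cdot e\ge2L^{11}-|k|\ge L^{11}$. The previous case now applies on $B(x_*,2)$, with $k_1$ and $H_1$, and gives \eqref{eq_goal}.
\end{proof}

\subsection{Lower bounds by means of Fekete points}\label{sub_fekete}

Increasing $M$, we may assume that it is as large as we please.

\begin{prop}\label{prop_main}
Assume \eqref{eq_class}, let $0<r\le1/4$, and put $L=\log(M/r)$. Then $S(2r)\ge\exp(-M^\gamma L^C)$.
\end{prop}

We fix the parameters
\[
K=L^{2000},\quad N=\lceil M^\gamma L^{C_1}\rceil,\quad N_0=L^2N,\quad \eta=e^{-(2q/a+\gamma+2)L}.
\]
Here $C_1\ge10$ will be chosen at the end. For $M$ large we have $N_0\le e^{(\gamma+1)L}$, and for this reason no constant below depends on $C_1$. We shall assume that
\begin{equation}\label{eq_small}
S(2r)<\exp(-KL^4N),
\end{equation}
and deduce that
\begin{equation}\label{eq_contra}
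N^\kappa\le L^CM^q.
\end{equation}
Since $\gamma\kappa=q$, this is false when $C_1$ is large, and Proposition \ref{prop_main} follows.

Consider the Kelvin transform $v(y)=|y|^{2-n}u(y/|y|^2)$ on the annulus $\A=\{1/8\le|y|\le1/r\}$. It solves $\Delta v=Wv$, where $W(y)=|y|^{-4}V(y/|y|^2)$, and
\begin{equation}\label{eq_W}
\int_\A|W|^q|y|^{2a}dy\le M^q.
\end{equation}
We have $|v|\le C$ on $\A$, and $|v|\le S(2r)$ for $|y|\ge1/(2r)$. By \eqref{eq_small}, a maximum point $x_*$ of $|u|$ on $\overline{B_1}$ satisfies $|x_*|>2r$. Its image $y_*\in\A$ has $|y_*|\ge1$ and $|v(y_*)|\ge e^{-nL}$.

In this subsection we prove \eqref{eq_contra} in all cases except $n=2$, $a<1$. Let
\[
\alpha=1/L,\qquad D(x)=(|x|^2+\eta^2)^{1/2},\qquad g(x)=D(x)^\alpha/\alpha.
\]
For $|x|\le2/r$ we have $c\le D^\alpha\le3$, and hence $0\le g\le3L$. Furthermore, $\nabla g=D^{\alpha-2}x$ and $g''=D^{\alpha-2}(I-(2-\alpha)D^{-2}x\otimes x)$, so that
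\begin{equation}\label{eq_g}
\|g''\|\le D^{\alpha-2},\qquad\tr_2g''\ge\alpha D^{\alpha-2},\qquad|g'''|\le CD^{\alpha-3}.
\end{equation}
Let $(y_1,\dots,y_N)\in\A^N$ maximize the upper semicontinuous function
\begin{equation}\label{eq_fekete}
\sum_i\big(\log|v(y_i)|+KN_0g(y_i)\big)+K\sum_{i<j}g(y_i-y_j).
\end{equation}
Then $e^{\psi_i}|v|$ attains a positive maximum over $\A$ at $y_i$, where
\begin{equation}\label{eq_psi}
\psi_i(y)=KN_0g(y)+K\sum_{j\ne i}g(y-y_j).
\end{equation}

We claim that
\begin{equation}\label{eq_interior}
1/4<|y_i|<1/(2r),\quad i=1,\dots,N.
\end{equation}
To see this, subtract the value of $\log|v|+\psi_i$ at $y_*$ from its value at $y$. If $|y|\le1/4$, then $g(y_*)-g(y)\ge1/2$, and the difference is at most $CL-KN_0/2+3KNL<0$. If $|y|\ge1/(2r)$, it is at most $\log S(2r)+CKN_0L$, which is negative by \eqref{eq_small}.

Now set
\[
f_i=KN_0D(y_i)^{\alpha-2}+K\sum_{j\ne i}D(y_i-y_j)^{\alpha-2},\qquad \rho_i=\tfrac14\min\Big(|y_i|,\min_{j\ne i}D(y_i-y_j)\Big).
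\]
By \eqref{eq_interior}, $B(y_i,\rho_i)\subset\A$. On this ball the functions $D(y)$ and $D(y-y_j)$ are comparable to their values at $y_i$. We also have $f_i\rho_i^2\ge cK$ and $|\nabla\psi_i(y_i)|\le e^{CL}f_i^{1/2}$. In view of \eqref{eq_g}, Proposition \ref{prop_local} applies, and gives
\begin{equation}\label{eq_each}
\int_{B(y_i,\rho_i)}|W|^qdy\ge L^{-C}\big(|\nabla\psi_i(y_i)|+f_i^{1/2}\big)^bf_i^{(a-b)/2}.
\end{equation}
If $|y_i-y_j|\le\eta$ for some $j\ne i$, then the right side is at least $L^{-C}\eta^{-a}\ge L^{-C}e^{2qL}$, contrary to \eqref{eq_W}. Thus $D(y_i-y_j)\le\sqrt2|y_i-y_j|$ for $i\ne j$, and the balls $B(y_i,\rho_i)$ are disjoint.

Let $\mu_i=|y_i|(|\nabla\psi_i(y_i)|+f_i^{1/2})$. We multiply \eqref{eq_each} by $|y_i|^a$, which is at most $C|y|^{2a}$ on $B(y_i,\rho_i)$, and sum. As $|y_i|^2f_i\ge N$, we obtain from \eqref{eq_W} that
\begin{equation}\label{eq_sum}
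N^{(a-b)/2}\sum_i\mu_i^b\le L^CM^q.
\end{equation}
On the other hand, $\nabla g$ is odd and $x\cdot\nabla g(x)\ge0$. This gives the virial inequality
\begin{align*}
\sum_i\mu_i&\ge\sum_iy_i\cdot\nabla\psi_i(y_i)\\
&=KN_0\sum_iy_i\cdot\nabla g(y_i)+K\sum_{i<j}(y_i-y_j)\cdot\nabla g(y_i-y_j)\ge cKN_0N\ge N^2.
\end{align*}

If $a\ge1$, then $b\ge1$, and H\"older's inequality yields $\sum\mu_i^b\ge N^{1+b}$. Since $1+(a+b)/2=\kappa$, \eqref{eq_sum} implies \eqref{eq_contra}. If $a<1$, then $b=a$. In this case $\sum\mu_i^a\ge(\sum\mu_i)^a\ge N^{2a}$, and also $\sum\mu_i^a\ge N^{1+a/2}$, because $\mu_i\ge N^{1/2}$. This proves \eqref{eq_contra} for $n\ge3$.

\subsection{The planar case with $q<3/2$}

Let $n=2$ and $a<1$. We identify $\R^2$ with $\C$. The virial inequality will be replaced by the following bound for a product.

\begin{lem}\label{lem_det}
Let $y_1,\dots,y_N\in\C$ be distinct, and let $N_0>0$. Then
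\[
\prod_{i=1}^N\bigg(\Big|N_0+\sum_{j\ne i}\frac{y_i}{y_i-y_j}\Big|^2+\sum_{j\ne i}\frac{|y_i|^2}{|y_i-y_j|^2}\bigg)^{1/2}\ge N_0^N.
\]
\end{lem}

\begin{proof}
Define $T:\C^N\to\C^N$ by
\[
(T\xi)_i=N_0\xi_i+y_i\sum_{j\ne i}\frac{\xi_i-\xi_j}{y_i-y_j}.
\]
The vectors $(y_i^m)_i$, $0\le m<N$, form a basis of $\C^N$. For $m\ge1$ we have
\[
\sum_{j\ne i}\frac{y_i^m-y_j^m}{y_i-y_j}=(N-m)y_i^{m-1}+\sum_{l=0}^{m-2}\Big(\sum_{j=1}^Ny_j^{m-1-l}\Big)y_i^l.
\]
Thus $T$ is triangular in this basis, with diagonal entries $N_0$ and $N_0+N-m$, $1\le m<N$. It follows that $\det T\ge N_0^N$. The lemma is now Hadamard's inequality for the rows of $T$ in the standard basis.
\end{proof}

We keep the parameters of Subsection \ref{sub_fekete} and the assumption \eqref{eq_small}, but now take $g(x)=\log|x|$ in \eqref{eq_fekete} and \eqref{eq_psi}. The maximizing points are distinct.

The property \eqref{eq_interior} still holds. Indeed, some H\"older norm of $u$ on $B_2$ is $\mathcal O(M)$, so that $|u|\ge1/2$ on a disc of radius $e^{-CL}$ about $x_*$. Hence there is $y'\in\A$ with $|y'|\ge1/2$ and $|v(y')|\ge1/2$, at distance at least $e^{-CL}$ from all the $y_j$. For $y\in\A$ we then have
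\[
\psi_i(y)-\psi_i(y')\le KN_0\log(|y|/|y'|)+CKNL,
\]
and we argue as before, with $y'$ in place of $y_*$.

Set
\[
d_i=\min\Big(|y_i|,\min_{j\ne i}|y_i-y_j|\Big),\qquad s_i=\frac{N_0}{|y_i|^2}+\sum_{j\ne i}\frac1{|y_i-y_j|^2},
\]
and $\mu_i=|y_i|(K^{-1}|\nabla\psi_i(y_i)|+s_i^{1/2})$. Lemma \ref{lem_det} shows that
\begin{equation}\label{eq_prod}
\prod_i\mu_i\ge N_0^N.
\end{equation}
We call $i$ \emph{good} if $d_i^2s_i\le L^5$. The weights $\psi_i$ are harmonic, and we have to modify them before using Proposition \ref{prop_local}.

\begin{lem}\label{lem_good}
If $i$ is good, then $d_i\le L^{-3}|y_i|$ and
\[
\int_{B(y_i,5d_i)}|W|^qdy\ge L^{-C}(\mu_i/|y_i|)^a.
\]
\end{lem}

\begin{proof}
Write $d=d_i$. Since $N_0\ge L^{12}$, we have $d\le L^{-3}|y_i|$, and so $d=|y_i-y_l|$ for some $l\neq i$. At most $100L^5$ of the other points lie within distance $10d$ of $y_i$. We can therefore choose $R\in[4d,5d]$ so that the circle $|y-y_i|=R$ is at distance at least $L^{-6}d$ from all the $y_j$. Put $\varepsilon=L^{-10}d$ and
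\[
\Psi(y)=K\bigg(N_0\log|y|+\frac12\sum_{j\ne i,l}\log(|y-y_j|^2+\varepsilon^2)+\frac{|y-y_i|^2}{100d^2}\bigg).
\]
On the ring $R-L^{-7}d\le|y-y_i|\le R$ we have $|y-y_l|\ge2d$ and $\varepsilon^2\sum_{j\ne i}|y-y_j|^{-2}\le CL^{-3}$. Hence, on this ring,
\[
\Psi\le\psi_i-K\log(2d)+K/3,\quad\text{while}\quad\Psi(y_i)\ge\psi_i(y_i)-K\log d.
\]
Recall that $e^{\psi_i}|v|$ is maximal at $y_i$. It follows that $e^\Psi|v|$ attains its maximum over the closed disc $|y-y_i|\le R$ at a point $z$ with $|z-y_i|<R-L^{-7}d$.

On this disc, treating separately the points within distance $10d$ of $y_i$, we get
\[
\|\Psi''\|\le KL^{26}d^{-2},\qquad|\Psi'''|\le KL^{36}d^{-3},\qquad\tr_2\Psi''=\Delta\Psi\ge\frac K{25d^2}.
\]
Moreover, $|\nabla\Psi(y_i)-\nabla\psi_i(y_i)|\le CK/d$, and consequently
\begin{equation}\label{eq_gradients}
|\nabla\Psi(z)-\nabla\psi_i(y_i)|\le L^C/d.
\end{equation}
In particular, $|\nabla\Psi(z)|\le e^{CL}/d$. Thus Proposition \ref{prop_local} applies at $z$, with $\rho=L^{-7}d$, $f=KL^{26}d^{-2}$, and $L^{27}$ in place of $L$. It gives the lower bound $L^{-C}(|\nabla\Psi(z)|+1/d)^a$. The lemma follows from \eqref{eq_gradients} and $s_i^{1/2}\le L^3/d$.
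\end{proof}

Let us show that $d_i\ge\eta$ for all $i$. Otherwise, choose $i$ with $d_i$ minimal. The points are then $d_i$-separated, and an area count gives $d_i^2s_i\le C\log(2N)+16N_0\eta^2\le CL$. So $i$ is good. Since $\mu_i/|y_i|\ge1/d_i$, Lemma \ref{lem_good} gives $\int_\A|W|^q\ge L^{-C}\eta^{-a}$, contrary to \eqref{eq_W}. In particular, $\mu_i\le e^{CL}$ for all $i$.

The discs $B(y_i,d_i/2)$ are disjoint. Therefore, if $\zeta$ is the origin or one of the $y_j$,
\[
\sum_{i:\,y_i\ne\zeta}\frac{d_i^2}{|y_i-\zeta|^2}\le C\int_{\eta/2\le|y-\zeta|\le3/r}\frac{dy}{|y-\zeta|^2}\le CL.
\]
It follows that $\sum_id_i^2s_i\le CL^3N$, so that at most $CN/L^2$ indices fail to be good. They contribute a factor of at most $e^{CN/L}$ to \eqref{eq_prod}. Hence the geometric mean of $\mu_i$ over the good indices is at least $N$, and
\[
\sum_{i\text{ good}}\mu_i^a\ge N^{1+a}/2.
\]
Finally, among the discs $B(y_i,5d_i)$, those with $d_i$ in a given dyadic range have bounded overlap, and there are $\mathcal O(L)$ such ranges. Lemma \ref{lem_good} and \eqref{eq_W} now give $N^{1+a}\le L^CM^q$, which is \eqref{eq_contra}. This finishes the proof of Proposition \ref{prop_main}.

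\subsection{Passage to arbitrarily small radii}

Let $r_0=M^{-(2\gamma+4)q/a}$ and $r_1=r_0/8$. For $r_1\le r\le1/2$, Theorem \ref{thm_main} follows from Proposition \ref{prop_main}. That proposition also allows us to choose $\tau\in\mathbb N+1/2$ with
\begin{equation}\label{eq_tau}
M^\gamma\le\tau\le M^\gamma(\log M)^C\le M^{\gamma+1},\qquad S(r_1)\ge e^{-\tau/2}.
\end{equation}
For $r<r_1$ we treat $V$ as a small perturbation in the classical Carleman estimate with the weight $|x|^{-\tau}$.

In the coordinates $x=e^t\omega$, the operator $P_\tau=|x|^{2-\tau}\Delta|x|^\tau$ multiplies $e^{i\sigma t}Y_l(\omega)$, where $Y_l$ is a spherical harmonic of degree $l$, by
\[
(i\sigma+\tau-l)(i\sigma+\tau+l+n-2).
\]
The modulus of this number is at least $c\tau^{-2}(1+\sigma^2+l^2)$. Thus, on $\R\times\mathbb S^{n-1}$,
\begin{equation}\label{eq_cyl}
\|w\|_{H^1}\le C\tau^2\|P_\tau w\|_{H^{-1}}.
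\end{equation}
The norm of $|x|^2V1_{B_{r_0}}$ in $L^q(dt\,d\omega)$ is at most $r_0^{a/q}M\le\tau^{-2}M^{-1}$. By Sobolev embedding, multiplication by this function maps $H^1$ to $H^{-1}$ with norm at most $C\tau^{-2}M^{-1}$, and so it can be absorbed in \eqref{eq_cyl}.

Let $\chi(t)$ be a cutoff with uniformly bounded derivatives, equal to $1$ for $r/2\le|x|\le r_0/2$ and supported in $r/4\le|x|\le r_0$. The commutator $[P_\tau,\chi]$ maps $L^2$ to $H^{-1}$ with norm $\mathcal O(\tau)$. Taking $w=|x|^{-\tau}\chi u$ in \eqref{eq_cyl}, we get
\begin{equation}\label{eq_last}
\||x|^{-\tau}\chi u\|_{L^2(dt\,d\omega)}\le C\tau^3\big((4/r)^\tau S(r)+(2/r_0)^\tau\big).
\end{equation}
Let $x_1$ be a maximum point of $|u|$ on $\overline{B_{r_1}}$. If $|x_1|\le r$, then $S(r)\ge e^{-\tau/2}$. Otherwise, we have $\chi=1$ and $|x|\le r_0/4$ on $B(x_1,|x_1|/2)$. The $L^2$--$L^\infty$ bound on this ball and \eqref{eq_last} then give
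\[
e^{-\tau/2}\le S(r_1)\le C\tau^3\big((r_0/r)^\tau S(r)+2^{-\tau}\big).
\]
The last term is absorbed for $M$ large. In both cases $S(r)\ge r^{C\tau}$, and Theorem \ref{thm_main} follows from \eqref{eq_tau}.

\section{Optimality of the exponents. Proof of Theorem \ref{thm_ex}}\label{sec_3}

Write $x=(s\cos\theta,s\sin\theta,x'')$ with $s\ge 0$ and $x''\in\R^{n-2}$, and let $R_\vartheta$ be the rotation $\theta\mapsto\theta+\vartheta$. Fix a nonzero $\varphi\in C_0^\infty(\R^{n-1})$, supported in the open unit ball, with $0\le\varphi\le1$. Set
\[
h(x)=\varphi\big(N(s-1/2),Nx''\big).
\]
Then $h\in C_0^\infty(B_1)$, and its support has measure $\mathcal O(N^{1-n})$. Consider
\[
\mathcal H=\{U\in H^1_0(B_{10}):U\circ R_\vartheta=e^{iN\vartheta}U\text{ for all }\vartheta\},\qquad E=\inf_{U\in\mathcal H,\ hU\ne0}\frac{\int|\nabla U|^2}{\int h|U|^2}.
\]
The test function $e^{iN\theta}h$ shows that $E\le CN^2$. By Rellich's theorem there is a minimizer $U$. The operator $\Delta+Eh$ commutes with the rotations $R_\vartheta$, so the Euler--Lagrange equation in $\mathcal H$ gives $\Delta U=VU$ in $B_{10}$, with $V=-Eh$. Clearly $\|V\|_{L^q}\le CN^{2-(n-1)/q}$.

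The function $U$ is smooth. Its Taylor polynomials at the origin have the same symmetry as $U$, and hence contain no terms of degree less than $N$. Let $u=\operatorname{Re}U$. It solves the same equation, and it is nonzero because $\operatorname{Im}U$ is a rotation of it. Since $u$ is harmonic outside $\operatorname{supp}h$ and vanishes on $\partial B_{10}$, the maximum of $|u|$ is attained in $\operatorname{supp}h\subset B_1$. Normalizing $u$, we obtain Theorem \ref{thm_ex}.

\begin{proof}[Proof of Corollary \ref{cor_main}]
Letting $r\to0$ in \eqref{eq_problem} for these examples, and then $N\to\infty$, we see that $\gamma_*(n,q)\ge q/(2q-n+1)$.

Next let $u$ be Meshkov's solution \cite{Me}, regarded as a function on $\R^n$, and translated and normalized so that $|u(0)|=\sup|u|=1$. The functions $u(R(e_1+x))$, $R\gg1$, satisfy \eqref{eq_class} with $M=CR^2$, and for them $S(1/2)\le Ce^{-cR^{4/3}}$. Hence $\gamma_*(n,q)\ge2/3$.

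By Theorem \ref{thm_main}, $\gamma_*\le q/\kappa$. When $\kappa=1+a$, this equals $q/(2q-n+1)$. When $n=2$ and $q\ge2$, it equals $4q/(3a+6)=2/3$. Finally, both $q/\kappa$ and $q/(2q-n+1)$ tend to $n/2$ as $q\to n/2$.
\end{proof}

\end{document}
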